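\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}

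\begin{document}

\title[Steady solitons and Calabi-Yau metrics on fibrations over cones]{Steady gradient K\"ahler-Ricci solitons and Calabi-Yau metrics on fibrations over cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a manifold with trivial canonical bundle that maps properly and equivariantly onto an affine cone of any dimension $d\geq1$. We show that if the cone is polystable for the push-forward of the Calabi-Yau volume form, then every Hamiltonian K\"ahler class of $M$ contains a complete steady gradient K\"ahler-Ricci soliton with volume growth $R^d$ and a complete Ricci-flat K\"ahler metric with volume growth $R^{2d}$. The cone and the fibres may be singular, and no model metric at infinity is needed. We also prove a converse. As an application, moduli spaces of Higgs bundles carry complete steady solitons.
\end{abstract}

\maketitle
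\tableofcontents

\section{Introduction}

\subsection{Overview}
A complete K\"ahler metric with K\"ahler form $\omega$ is a \emph{steady gradient K\"ahler-Ricci soliton} if
\[
\Ric(\omega)=\ddb f=\tfrac12\mathcal L_X\omega
\]
for a real function $f$ whose gradient $X$ is real holomorphic. Like Ricci-flat K\"ahler metrics, these solitons live on manifolds with vanishing first Chern class. One would like an existence theory for them comparable to Yau's theorem.

The first examples, due to Hamilton \cite{Ham} and Cao \cite{Cao}, have large symmetry groups, as do the recent families in \cite{AC,CCL}. Without such symmetry, existence results fall into two groups. Following a gluing construction of Biquard-Macbeth \cite{BMa}, Conlon-Deruelle \cite{CD} found a soliton in every K\"ahler class of an equivariant crepant resolution of a Calabi-Yau cone with smooth link. Sch\"afer \cite{Sch} adapted their method to crepant resolutions of $(\C\times Y)/\Gamma$, with $Y$ compact Calabi-Yau and $\Gamma$ finite cyclic.

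In both cases the manifold $M^n$ maps properly onto a cone, whose dimension $d$ is $n$ in the first case and $1$ in the second. The Ricci-flat theory has the same two ends: see \cite{TY,Joy,Got,vC,CH,CDR,Pre} for $d=n$ and \cite{BMi,Hein} for $d=1$. The constructions of \cite{CD,Sch} correct an accurate approximate solution at infinity. If $1<d<n$, then singular fibres typically run out to infinity, and no such approximate solution is available. The Hitchin fibration is the basic example. In this article we treat all values of $d$, and both equations, by a single argument.

\subsection{Main results}
\begin{definition}\label{def}
A \emph{conical Calabi-Yau fibration} consists of the following data.
\begin{enumerate}
\item A connected complex manifold $M$ of dimension $n\geq2$ with a nowhere vanishing holomorphic $n$-form $\Omega$. We write $\Theta:=i^{n^2}\Omega\wedge\bar\Omega$.
\item A proper holomorphic surjection $\pi:M\to C_0$, with connected fibres, onto a normal affine variety $C_0\subset\C^N$ of dimension $d\geq1$.
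\item A compact torus $T$ whose complexification acts holomorphically on $M$ and diagonally on $\C^N$. The map $\pi$ is equivariant, $\Omega$ is an eigenvector, and the action on $C_0$ has finite kernel.
\item A vector field $X$ with $JX\in\mathfrak t$ such that $Z:=\frac12(X-iJX)$ satisfies $Zz_k=a_kz_k$ with $a_k>0$ for all $k$, and $\mathcal L_Z\Omega=\Omega$.
\end{enumerate}
\end{definition}

The cone may be singular away from its vertex, and the fibres may be singular or jump in dimension. A K\"ahler class is \emph{Hamiltonian} if it contains a $T$-invariant K\"ahler form for which the action of $T$ is Hamiltonian. This is automatic if $b_1(M)=0$. We let $\mathfrak t_0\subset\mathfrak t$ be the annihilator of $\Omega$ and set $G:=\exp(J\mathfrak t_0)$.

Let $\gamma_x$ be the flow of $\frac12X$. A \emph{cone potential} is a locally bounded $T$-invariant plurisubharmonic function $\rho$ on $C_0\setminus\{0\}$ with $\rho\circ\gamma_x=\rho+x$. It is a \emph{Calabi-Yau potential} if
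\begin{equation}\label{cone}
(\ddb e^{\rho/d})^d=c\,\pi_*\Theta\qquad\text{for some }c>0.
\end{equation}
For $d=n$ this says that $e^{\rho/d}$ is the potential of a Ricci-flat K\"ahler cone metric. For $d<n$ it is a conical version of the twisted K\"ahler-Einstein equation of Song-Tian \cite{ST}. Equation \eqref{cone} is the Euler-Lagrange equation of the Ding functional $\cD$, defined in \eqref{ding} below. We call the fibration \emph{polystable} if some Calabi-Yau potential $\rho_*$ minimises $\cD$ and every Calabi-Yau potential has the form $\sigma^*\rho_*+\text{constant}$ with $\sigma\in G$.

\begin{mtheorem}[Existence]\label{main}
Let $\pi:M\to C_0$ be a polystable conical Calabi-Yau fibration. Then every Hamiltonian K\"ahler class of $M$ contains
\begin{enumerate}
\item a complete $T$-invariant steady gradient K\"ahler-Ricci soliton with soliton vector field $X$, which is not Ricci-flat and whose large balls have volume comparable to $R^d$;
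\item a complete $T$-invariant Ricci-flat K\"ahler metric whose large balls have volume comparable to $R^{2d}$.
\end{enumerate}
In both cases $X=\nabla f$ for a proper function $f$, whose level sets are asymptotic to those of $\rho_*$ in the following sense. Put $\Lambda(\tau):=\tau+(d-1)\log\tau$ in case \textnormal{(i)} and $\Lambda(\tau):=d\log\tau$ in case \textnormal{(ii)}. There exist $\sigma_\tau\in G$ such that the restriction of $\rho_*-\Lambda(\tau)$ to $\sigma_\tau(\{f=\tau\})$, viewed as a function on the space of flow lines of $X$, stays uniformly bounded and converges in $L^1$ to a constant as $\tau\to\infty$.
\end{mtheorem}

For $d=n$ and $T$ a maximal torus, polystability follows from the existence of a Ricci-flat K\"ahler cone metric; see \cite{Li} and \cite[Section 4]{LWX}. Thus (i) gives a new proof of existence in the setting of \cite{CD}. The main new case is $d<n$. We prove neither uniqueness nor smooth convergence at infinity, so where the theorems of \cite{CD,Sch} apply, they give finer information about the metric.

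The hypothesis on the cone cannot be dropped if one asks for these asymptotics. Call a $T$-invariant soliton or Ricci-flat metric \emph{radial} if $X=\nabla f$, where $f\to+\infty$ at infinity and $\rho-\Lambda(f)$ is bounded outside a compact set for one, and hence every, cone potential $\rho$. Write $M^\circ:=M\setminus\pi^{-1}(0)$. We call the fibration \emph{rigid} if $T$ is a circle acting freely on $M^\circ$ outside an analytic subset of codimension two, $b_1(M^\circ)=0$, and the only holomorphic vector fields on $M^\circ$ commuting with $Z$ are the multiples of $Z$.

\begin{mtheorem}[Characterisation]\label{converse}
For a rigid conical Calabi-Yau fibration with $M$ K\"ahler, the following are equivalent.
\begin{enumerate}
\item Equation \eqref{cone} has a solution.
\item Some K\"ahler class contains a radial steady soliton with vector field $X$, or a radial Ricci-flat metric.
\item Every K\"ahler class contains both, and they may be taken to be complete.
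\end{enumerate}
\end{mtheorem}

\begin{mcor}\label{examples}
The conclusions of Theorem \ref{main} hold for the following manifolds.
\begin{enumerate}
\item The moduli space of stable trace-free Higgs bundles of rank $k\geq2$, with fixed determinant of degree coprime to $k$, on a curve of genus $g\geq3$. Here $d=\frac n2=(k^2-1)(g-1)$.
\item The canonical bundle of a simply connected compact K\"ahler manifold $Y$ without holomorphic vector fields, such that $|-K_Y|$ is a base-point-free pencil whose members are connected and at worst nodal. Here $d=2$. A generic rational elliptic surface is such a $Y$.
\item Every conical Calabi-Yau fibration with $d=1$.
\end{enumerate}
\end{mcor}

The spaces in (i) are of course already known to be hyperk\"ahler. The new assertion there is the existence of the solitons.

\subsection{The $C^0$-estimate}
We solve the equation on an exhausting sequence of domains and show that the solutions converge after being moved by elements of $G$. Everything rests on a bound for the potentials that is uniform across scales.

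K\"ahler reduction at the level $\{f=\tau\}$ gives a transverse K\"ahler form $\omega_\tau$ on the link of $M$. As in the work of La Nave-Tian \cite{LT}, the equation becomes a second order evolution equation for $\omega_\tau$. The classes of $\omega_\tau/\tau$ collapse onto a class pulled back from the cone. We find a functional, the Ding functional minus a multiple of a relative entropy, that is monotone in $\tau$ up to errors which disappear under blow-down. These errors need not be summable over the scales. We look instead at the largest scale at which the potentials cease to be controlled, and show that the functional is constant on the corresponding blow-down. That blow-down is then a Calabi-Yau potential, which contradicts the choice of scale. Only pluripotential estimates enter, and this is why singular fibres do no harm.

Several tools are borrowed. The monotonicity generalises that of the Ding functional along the Fano K\"ahler-Ricci flow \cite{BBEGZ}. Proposition \ref{yau} is proved by the method of Guo-Phong-Tong \cite{GPT}, and Lemma \ref{conv} uses integrations by parts as in B\l ocki \cite{Blo}. The barrier in Lemma \ref{comparison} is modelled on the smoothing estimate of Guedj-Zeriahi \cite{GZ}. For solitons, Proposition \ref{grad} is a variant of Chen's local scalar curvature bound \cite{Che}.

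\subsection{Outline of paper}
Section \ref{prelim} sets up pluripotential theory on the link. In Section \ref{setup} we rewrite the equation on the level sets of $f$, and in Section \ref{apriori} we derive the a priori estimates. Solutions on large domains are constructed in Section \ref{finite}. Section \ref{blow} contains the monotonicity formula. Theorem \ref{main} is proved in Section \ref{proofA}, and Theorem \ref{converse} and Corollary \ref{examples} are proved in Section \ref{proofB}.

\section{Preliminaries}\label{prelim}

Fix a conical Calabi-Yau fibration and an invariant K\"ahler form $\theta$ for which $T$ is Hamiltonian. Set $m:=n-1$, $r:=n-d$ and $E:=\pi^{-1}(0)$. All functions and forms are $T$-invariant, so that $Z$ acts on functions as $\frac12X$. Note that $\gamma_x^*\Theta=e^x\Theta$. Unless stated otherwise, $C$ denotes a constant depending only on the fibration and on $\theta$.

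\subsection{The link}
Define $\rho_0$ on $\C^N\setminus\{0\}$ by $\sum_k|z_k|^2e^{-a_k\rho_0}=1$. Then $Z\rho_0=1$. Since the unit sphere is strictly pseudoconvex, $\omega_B:=\ddb\rho_0$ is semipositive with kernel $\C Z$. We pull both back to $M^\circ$, where $\omega_B^{d}=0$ and $\omega_B^{d-1}\not\equiv0$. Sublevel sets of $\rho_0$ are understood to contain $E$, so they are compact.

The \emph{link} $\Sigma\cong\{\rho_0=0\}$ is the space of flow lines of $X$ in $M^\circ$. It is compact and connected, and the orbits of $JX$ foliate it with transverse complex dimension $m$. A form on $M^\circ$ is \emph{basic} if it is invariant under $X$ and annihilated by contraction with $Z$ and $\bar Z$. For a basic $(m,m)$-form $\alpha$ we write $\int\alpha:=\int_{\{\rho_0=0\}}\alpha\wedge d^c\rho_0$. Stokes' theorem holds for this integral because $dd^c\rho_0$ is basic, and local pluripotential theory applies in foliation charts. Define the basic volume form $\lambda$ by
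\[
\Theta=n\,e^{\rho_0}\,i\partial\rho_0\wedge\bar\partial\rho_0\wedge\lambda ,
\]
and scale $\Omega$ so that $\int\lambda=1$.

Let $f_\theta$ satisfy $\iota_Z\theta=i\bar\partial f_\theta$, with the constant chosen so that $f_\theta<0$ on $\{\rho_0\leq0\}$. Define $u_\theta$ on $M^\circ$ by $Zu_\theta=f_\theta$ and $u_\theta|_{\{\rho_0=0\}}=0$. Then
\[
\vartheta:=\theta-\ddb u_\theta
\]
is closed and basic. Along $\{\rho_0=0\}$ it equals $\theta-f_\theta\omega_B$ on $\ker\partial\rho_0$, so it is transversely K\"ahler. The function
\[
V(\tau):=\int(\vartheta+\tau\omega_B)^m
\]
is a polynomial of degree $d-1$ with nonnegative coefficients and $V(0)>0$.

We use the following standard fact throughout. The basic $(\omega_B+\vartheta)$-plurisubharmonic functions with supremum zero form a compact subset of $L^q(\lambda)$ for every $q<\infty$. Moreover, if $\varphi_j\to\varphi$ in $L^1$, then $\sup\varphi_j\to\sup\varphi$ and $\limsup\varphi_j\leq\varphi$ pointwise.

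\subsection{The Ding functional}
Let $\cH$ be the space of bounded basic $\omega_B$-plurisubharmonic functions. These are constant on the fibres of $\pi$, and $\phi\mapsto\rho_0+\phi$ identifies $\cH$ with the space of cone potentials. For $\phi\in\cH$, define the probability measures
\[
\MA(\phi):=\frac{(\omega_B+\ddb\phi)^{d-1}\wedge\vartheta^r}{\int\omega_B^{d-1}\wedge\vartheta^r},\qquad
\nu_\phi:=\frac{e^{-\phi}\lambda}{\int e^{-\phi}\lambda}.
\]
By fibre integration, $\pi_*\MA(\phi)$ is the normalised transverse Monge-Amp\`ere measure of $\rho_0+\phi$ on the link of $C_0$. Hence \eqref{cone} is equivalent to $\pi_*\MA(\phi)=\pi_*\nu_\phi$. The Monge-Amp\`ere energy and the Ding functional are
\begin{equation}\label{ding}
\cE(\phi):=\int_0^1\!\!\int\phi\,\MA(t\phi)\,dt,\qquad \cD(\phi):=-\log\int e^{-\phi}\lambda-\cE(\phi).
\end{equation}
Both are Lipschitz for the supremum norm, and $\cE$ is concave:
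\begin{equation}\label{concave}
\cE(\phi')-\cE(\phi)\leq\int(\phi'-\phi)\MA(\phi).
\end{equation}

For $\sigma=\exp(J\xi)\in G$, put $|\sigma|:=|\xi|$ and $\alpha_\sigma:=\sigma^*\rho_0-\rho_0$. The group $G$ acts on $\cH$ by $\sigma\cdot\phi:=\sigma^*\phi+\alpha_\sigma$.

\begin{lemma}\label{gauge}
\begin{enumerate}
\item There are basic functions $\eta_\sigma$, depending smoothly on $\sigma$, with $|\eta_\sigma|\leq C|\sigma|$ and $\sigma^*\vartheta=\vartheta+\ddb\eta_\sigma$, such that $\sigma^*u_\theta+\eta_\sigma-u_\theta$ extends smoothly to $M$.
\item $\osc\alpha_\sigma\geq|\sigma|/C$.
\item If $\cD$ is bounded below, then it is $G$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $Y=J\xi=\nabla^\theta h$. Then $\mathcal L_Y\theta=2\ddb h$ and $2Zh=Yf_\theta$. So $2h-Yu_\theta$ is basic, and hence bounded by $C|\xi|$. Take $\eta_\sigma:=\int_0^1\exp(tY)^*(2h-Yu_\theta)\,dt$.

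(ii) Let $\sigma^*|z_k|^2=e^{b_k}|z_k|^2$, and consider those $z_k$ that do not vanish identically on $C_0$. The basic function $l_k:=a_k^{-1}\log|z_k|^2-\rho_0$ satisfies $\sigma^*l_k=l_k+b_k/a_k-\alpha_\sigma$. Comparing suprema gives $\inf\alpha_\sigma\leq b_k/a_k\leq\sup\alpha_\sigma$. The numbers $b_k/a_k$ are linear in $\xi$, and they are all equal only if $\xi\in\R JX\cap\mathfrak t_0=\{0\}$.

(iii) Since $\sigma^*\Theta=\Theta$, we have $\sigma^*\lambda=e^{-\alpha_\sigma}\lambda$, so the first term of $\cD$ is invariant. Since $\pi_*\MA$ is equivariant, $\cE(\sigma\cdot\phi)-\cE(\phi)$ is independent of $\phi$. It is therefore a homomorphism $G\to\R$, which vanishes if $\cD$ is bounded below.
\end{proof}

\subsection{Collapsing Monge-Amp\`ere equations}
For $0<\epsilon\leq1$, set $\omega_\epsilon:=\omega_B+\epsilon\vartheta$ and $v_\epsilon:=\int\omega_\epsilon^m$.

\begin{prop}\label{yau}
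Let $\tau\geq1$, and let $g>0$ be a smooth basic function with $\int g\lambda=1$. Then there is a smooth basic function $w$ with $\sup w=0$ such that $\vartheta+\tau\omega_B+\ddb w$ is transversely K\"ahler with volume form $V(\tau)g\lambda$. Moreover $w\geq-C\tau$, where $C$ depends in addition only on a bound for $\|g\|_{L^2(\lambda)}$.
\end{prop}

\begin{proof}
Existence and uniqueness are the transverse Calabi-Yau theorem \cite[Section 3.5]{ElK}. Put $\epsilon:=1/\tau$, $\varphi:=w/\tau$ and $a:=m/(m+1)$. Fix $s\geq0$ and a smooth basic function $h>(-\varphi-s)_+$, and let $A:=\int hg\lambda$. Solve
\[
(\omega_\epsilon+\ddb\chi)^m=v_\epsilon A^{-1}hg\lambda,\qquad \sup\chi=0.
\]
The function $\underline\varphi:=-a^{-1}A^{1-a}(A-\chi)^a$ is convex in $\chi$, with derivative $t:=A^{1-a}(A-\chi)^{a-1}\in(0,1]$. Hence $\omega_\epsilon+\ddb\underline\varphi\geq t(\omega_\epsilon+\ddb\chi)$. At a minimum of $\varphi-\underline\varphi$ we therefore have $h\leq At^{-m}\leq-\underline\varphi$. It follows that $-\varphi-s\leq-\underline\varphi$ everywhere.

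Let $h$ decrease to $(-\varphi-s)_+$, and put $A_s:=\int(-\varphi-s)_+g\lambda\leq C$. Since $\chi$ is bounded in every $L^q$, we obtain
\[
\|(-\varphi-s)_+\|_{L^q}\leq C_qA_s^{1/(m+1)}.
\]
Let $U(s)$ be the $\lambda$-measure of $\{\varphi<-s\}$. H\"older's inequality gives $A_s\leq CA_s^{1/(m+1)}U(s)^{1/2-1/q}$. With $q=4m+2$, these two bounds yield $t^qU(s+t)\leq CU(s)^2$ for all $s,t>0$. By De Giorgi's iteration lemma, $U(s)=0$ for $s\geq C$.
\end{proof}

For a bounded basic $\omega_\epsilon$-plurisubharmonic function $\varphi$, let
\[
\cE_\epsilon(\varphi):=\frac1{v_\epsilon}\int_0^1\!\!\int\varphi\,(\omega_\epsilon+t\,\ddb\varphi)^m\,dt .
\]
Derivatives in $\epsilon$ are taken with $\varphi$ fixed. Since $\epsilon\vartheta\leq\omega_\epsilon$, we have
\begin{equation}\label{Ebound}
|\cE_\epsilon(\varphi)|+|\epsilon\partial_\epsilon\cE_\epsilon(\varphi)|\leq C\sup|\varphi|.
\end{equation}

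\begin{lemma}\label{conv}
Let $\epsilon_j\to0$, and let $\varphi_j$ be uniformly bounded smooth basic functions such that $\omega_j:=\omega_{\epsilon_j}+\ddb\varphi_j$ is transversely K\"ahler. Set $\mu_j:=\omega_j^m/v_{\epsilon_j}$. Suppose that $\varphi_j\to\phi\in\cH$ in $L^1(\lambda)$ and that $\int(\varphi_j-\phi)\mu_j\to0$. Then
\[
\pi_*\mu_j\to\pi_*\MA(\phi)\ \text{ weakly},\qquad \cE_{\epsilon_j}(\varphi_j)\to\cE(\phi),\qquad (\epsilon\partial_\epsilon\cE_{\epsilon})(\varphi_j)\big|_{\epsilon=\epsilon_j}\to0 .
\]
\end{lemma}

\begin{proof}
Write $\epsilon=\epsilon_j$, $h:=\varphi_j-\phi$ and $\omega':=\omega_\epsilon+\ddb\phi\geq\epsilon\vartheta$. Since $(\omega_B+\ddb\phi)^d=0$, binomial expansion gives, in total variation,
\begin{equation}\label{expand}
v_\epsilon^{-1}\omega'^m=\MA(\phi)+O(\epsilon),\qquad v_\epsilon^{-1}m\,\epsilon\vartheta\wedge\omega'^{m-1}=r\MA(\phi)+O(\epsilon).
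\end{equation}
Integration by parts gives
\[
0\leq I_j:=\frac1{v_\epsilon}\sum_{k=0}^{m-1}\int i\partial h\wedge\bar\partial h\wedge\omega_j^k\wedge\omega'^{m-1-k}=\int h\,(v_\epsilon^{-1}\omega'^m-\mu_j).
\]
By Fatou's lemma, $\limsup\int h\,\MA(\phi)\leq0$. Hence $I_j\to0$ and $\int h\,\MA(\phi)\to0$.

Let $\chi$ be a smooth basic function on $\C^N\setminus\{0\}$. Then $i\partial\chi\wedge\bar\partial\chi\leq C_\chi\omega_B\leq C_\chi\omega_\epsilon$. Integration by parts and the Cauchy-Schwarz inequality give $|\int\chi(\mu_j-v_\epsilon^{-1}\omega'^m)|\leq C_\chi I_j^{1/2}$. This proves the first assertion.

Next put $\omega^t:=\omega'+t\,\ddb h$, so that $\cE_\epsilon(\varphi_j)-\cE_\epsilon(\phi)=v_\epsilon^{-1}\int_0^1\int h\,(\omega^t)^m\,dt$. Applying $\epsilon\partial_\epsilon$ to the right-hand side produces a bounded multiple of itself together with
\[
v_\epsilon^{-1}\int_0^1\!\!\int h\,m\,\epsilon\vartheta\wedge(\omega^t)^{m-1}dt .
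\]
In both integrals, replacing $\omega^t$ by $\omega'$ costs $O(I_j)$, by an integration by parts and $\epsilon\vartheta\leq\omega'$. By \eqref{expand}, both therefore tend to zero. Finally, $\cE_\epsilon(\phi)$ is a rational function of $\epsilon$ that is regular at $\epsilon=0$, with value $\cE(\phi)$ there.
\end{proof}

\section{The equation set-up}\label{setup}

\subsection{The complex Monge-Amp\`ere equation}
A \emph{potential} on an open set $U\supset E$ is a function $u$ on $U\setminus E$ such that $\varphi:=u-u_\theta$ extends smoothly to $U$. We associate to it
\[
\omega=\omega_u:=\vartheta+\ddb u=\theta+\ddb\varphi,\qquad f:=Zu=f_\theta+Z\varphi .
\]
If $\omega>0$, then $X=\nabla f$ and $Zf=Q:=|Z|^2_\omega$. On the compact invariant set $E$, the extrema of $f$ then occur at zeros of $Z$, where $f=f_\theta$. Thus $\min_Ef_\theta\leq f<0$ on $E$. For $\kappa\in\{0,1\}$ we consider the equation
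\begin{equation}\label{eq}
e^{\kappa f}\omega^n=\Theta,\qquad\omega>0 .
\end{equation}
It implies $\Ric(\omega)=\kappa\,\ddb f=\frac\kappa2\mathcal L_X\omega$. So $\kappa=1$ gives steady solitons and $\kappa=0$ gives Ricci-flat metrics.

\begin{definition}
A \emph{solution of height} $\ell\in(0,\infty]$ is a potential solving \eqref{eq} on an open set $U\supset E$ with $\gamma_{-x}(U)\subset U$ for $x\geq0$, such that $f:U\to(-\infty,\ell)$ is proper.
\end{definition}

If $u$ is a solution of height $\ell$ and $\sigma\in G$, then so is $\sigma\cdot u:=\sigma^*u+\eta_\sigma$, by Lemma \ref{gauge}(i). We refer to the choice of $\sigma$ as a \emph{gauge}.

A function $u$ is a \emph{strict subsolution} at a point if $\omega_u>0$ and $e^{\kappa Zu}\omega_u^n>\Theta$ there. It is a \emph{strict supersolution} if $e^{\kappa Zu}\omega^n<\Theta$ for every positive form $\omega\leq\omega_u$ at that point. A solution minus a strict subsolution has no interior minimum, and a solution minus a strict supersolution has no interior maximum.

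\begin{lemma}\label{core}
For $x$ large, the potential $\gamma_x^*u_\theta$ is a strict subsolution on $\{\rho_0\leq-x\}$. On any given compact set, $\gamma_{-x}^*u_\theta$ is a strict supersolution for $x$ large.
\end{lemma}

\begin{proof}
Write $e^{\kappa f_\theta}\theta^n=F\Theta$. For $u=\gamma_x^*u_\theta$ we have $e^{\kappa f}\omega_u^n=e^x(F\circ\gamma_x)\Theta$.
\end{proof}

\subsection{The equation on the level sets}
Let $u$ be a solution of height $\ell$ and let $0\leq\tau<\ell$. Along each flow line in $M^\circ$, the function $u$ is strictly convex in $\rho_0$, and $f$ takes the value $\tau$ exactly once, say where $\rho_0=x_\tau$. Define a basic function by the Legendre transform along flow lines,
\[
\psi_\tau:=\inf\,(u-\tau\rho_0).
\]
With dots denoting derivatives in $\tau$, we have $\dot\psi_\tau=-x_\tau$ and $\dot x_\tau=1/Q$. The form
\[
\omega_\tau:=\vartheta+\tau\omega_B+\ddb\psi_\tau
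\]
agrees along $\{f=\tau\}$ with $\omega$ on the orthogonal complement of $Z$. So it is transversely K\"ahler, and $\omega^n=nQ\,i\partial\rho_0\wedge\bar\partial\rho_0\wedge\omega_\tau^m$ there. Equation \eqref{eq} becomes
\begin{equation}\label{level0}
e^{\kappa\tau}\omega_\tau^m=\dot x_\tau e^{x_\tau}\lambda .
\end{equation}

Let $W(\tau):=\int e^{x_\tau}\lambda$. Up to a fixed factor this is $\int_{\{f\leq\tau\}}e^{\kappa f}\omega^n$, and it does not depend on the solution. This is the usual Duistermaat-Heckman argument. If $v$ is a smooth function vanishing on $[\tau,\infty)$, then Stokes' theorem shows that $\int v(f)\omega^n$ is constant along the segment from $\omega$ to $\theta+\ddb h(\rho_0)$, where $h$ is convex, vanishes near $-\infty$, and is sufficiently steep.

By \eqref{level0}, $\dot W=e^{\kappa\tau}V$. Set $\beta(\tau):=W/(\tau\dot W)$. Then $W/\dot W\leq C(1+\tau)$ for $\tau\geq0$, and as $\tau\to\infty$,
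\begin{equation}\label{W}
\frac{\dot W}{W}=\kappa+O(\tau^{-1}),\qquad \beta\to\beta_\infty:=\frac{1-\kappa}{d},\qquad\tau\dot\beta\to0 .
\end{equation}
Also $\log W-\Lambda$ has a finite limit, with $\Lambda$ as in Theorem \ref{main}. Finally we put
\[
\Xi_\tau:=\psi_\tau+\int_1^\tau\log W,\qquad p_\tau:=e^{-\dot\Xi_\tau}\lambda,\qquad\mu_\tau:=\frac{\omega_\tau^m}{V(\tau)} .
\]
Since $\dot\Xi_\tau=\log W-x_\tau$, both $p_\tau$ and $\mu_\tau$ are probability measures, and \eqref{level0} reads
\begin{equation}\label{level}
\mu_\tau=\Big(1-\frac W{\dot W}\,\ddot\Xi_\tau\Big)p_\tau=p_\tau+\beta\,\tau\dot p_\tau .
\end{equation}
In the gauge $\sigma$, the function $\Xi_\tau$ is replaced by $\Xi^\sigma_\tau=\sigma^*\Xi_\tau+\tau\alpha_\sigma+\eta_\sigma$. By Lemma \ref{gauge}, there is a constant $\tau_G$ such that
\begin{equation}\label{proper}
|\sigma|\leq \frac C\tau\,(\osc\Xi_\tau+\osc\Xi^\sigma_\tau)\qquad\text{for }\tau\geq\tau_G .
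\end{equation}

\section{A priori estimates}\label{apriori}

\subsection{A priori estimate on the vector field}
\begin{prop}\label{grad}
Let $u$ be a solution of height $\ell$. If $\kappa=1$, then $Q\leq(1+(\ell-f)^{-1})^{8n^2}$. If $\kappa=0$, then $Q\leq C\tau$ on $\{f\leq\tau\}$ whenever $1\leq\tau\leq\ell/2$. In both cases,
\begin{equation}\label{semi}
\ddot\Xi_\tau\leq\frac C\tau+\frac C{\ell-\tau}\qquad\text{for }1\leq\tau<\ell .
\end{equation}
\end{prop}

\begin{proof}
Let $L:=\Delta+\kappa Z$, where $\Delta=\tr_\omega\ddb$. Applying $\mathcal L_Z$ to \eqref{eq} gives $Lf=1$, and Bochner's formula gives $LQ=|\nabla Z|^2$. Here $\nabla Z$ is the Hermitian endomorphism $\ddb f$, whose trace is $1-\kappa Q$.

Fix $\tau_1<\ell$, and let $b$ be an increasing function that blows up at $\tau_1$. At a maximum of $\log Q-b(f)$, the vector $Z$ is an eigenvector of $\nabla Z$ with eigenvalue $b'Q$. Hence $Q\,L\log Q$ is the sum of the squares of the other eigenvalues, and
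\begin{equation}\label{atmax}
(\kappa Q+b'Q-1)^2\leq nQ(b'+b''Q).
\end{equation}
Put $\delta:=\tau_1-f$ and $k:=8n^2$.

For $\kappa=0$, take $b=-k\log\delta$. Then \eqref{atmax} gives $Q\leq C\delta$ at the maximum. Thus $Q\delta^k\leq C(1+\tau_1)^{k+1}$ on $\{f<\tau_1\}$, and we take $\tau_1=3\tau/2$.

For $\kappa=1$, take $b=k\log(1+1/\delta)$ and suppose that $Q>e^b$ at the maximum. With $q:=1-e^{-b}$, \eqref{atmax} gives
\[
(q+b')^2<n(b'e^{-b}+b'').
\]
We show that this is impossible. Put $y:=\delta/(1+\delta)$. By the arithmetic-geometric mean inequality, $q=1-y^k\geq k(1-y)y^{(k-1)/2}$, so that
\[
b'e^{-b}=ky^{k-1}(1-y)^2\leq q^2/k .
\]
Also $b''\leq2b'/\delta$, so it suffices to check that $2n/\delta\leq b'+2q$. If $1+\delta\leq4n$, then $b'=k/(\delta(1+\delta))\geq2n/\delta$. Otherwise $\delta\geq2n$, and $q\geq k/(k+\delta)\geq n/\delta$. Hence $Q\leq e^b$, and we let $\tau_1\to\ell$.

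Finally, \eqref{semi} follows from $\ddot\Xi=\dot W/W-1/Q$ and \eqref{W}.
\end{proof}

\subsection{$C^0$-estimates between two levels}
\begin{lemma}\label{comparison}
Let $u$ be a solution of height $\ell$, let $1\leq s_1<\ell$ and $0\leq s_0\leq s_1/2$, and put $\delta:=s_1-s_0$. Let $w_0,w_1$ be smooth basic functions such that $w_1\leq\Xi_{s_1}$ and the two forms $\vartheta+s_k\omega_B+\ddb w_k$ are transversely K\"ahler. Suppose that one of them has volume form at least $A^{-1}V(s_1)e^{(w_0-w_1)/\delta}\lambda$. Then for $s\in[s_0,s_1]$ and $t:=(s_1-s)/\delta$,
\[
\Xi_s\geq(1-t)w_1+tw_0-C(A)s_1 .
\]
\end{lemma}

\begin{proof}
Define $b(s)$ by $b(s_1)=0$ and $\dot b=n\log(t(1-t))-K$, with $K>0$ to be chosen. Then $0\leq b\leq C(1+K)s_1$. Consider a minimum of
\[
\Xi_s-(1-t)w_1-tw_0+b(s)
\]
on $\Sigma\times[s_0,s_1]$. It does not occur at $s_0$, where $\dot b=-\infty$. At an interior minimum we have $\dot\Xi=(w_1-w_0)/\delta-\dot b$ and $\ddot\Xi\geq-\ddot b$. Moreover $\omega_s$ dominates the corresponding convex combination of the two given forms. So \eqref{level} gives
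\[
A^{-1}(t(1-t))^m\leq\Big(1+\frac W{\dot W}\,\ddot b\Big)e^{\dot b}\leq Ce^{-K}(t(1-t))^m ,
\]
where we used $W/\dot W\leq C\delta$ and $\ddot b\leq n/((1-t)\delta)$. This is false for $K=K(A)$ large. The minimum therefore occurs at $s_1$, and it is nonnegative.
\end{proof}

\begin{prop}\label{C0}
Let $u$ be a solution of height $\ell$ and let $1\leq\tau<\ell$. Add a constant to $u$ so that $\sup\Xi_\tau=0$.
\begin{enumerate}
\item For $1\leq s\leq\tau$, we have $\inf\Xi_\tau-C\tau\leq\Xi_s\leq C\tau$.
\item If $\int e^{-4\Xi_\tau/\tau}\lambda\leq A$, then $|\Xi_s|\leq C(A)\tau$ for $1\leq s\leq\tau/2$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Since $p_s$ is a probability measure, Jensen's inequality gives $\int\dot\Xi_s\lambda\geq0$. Hence $\sup\Xi_s\leq\int\Xi_s\lambda+Cs\leq C\tau$. For the lower bound, let $w$ be given by Proposition \ref{yau} at level $\tau$ with $g=1$. Apply Lemma \ref{comparison} with $s_0=0$, $s_1=\tau$, $w_0=\inf\Xi_\tau$ and $w_1=w+\inf\Xi_\tau$.

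(ii) Let $w_0$ be given by Proposition \ref{yau} at level $\tau/2$, with $g$ proportional to $e^{-2\Xi_\tau/\tau}$. Then $\|g\|_{L^2}^2\leq A$, so $-C(A)\tau\leq w_0\leq0$. Lemma \ref{comparison} applies with $s_0=\tau/2$, $s_1=\tau$ and $w_1=\Xi_\tau$, and gives $\Xi_{\tau/2}\geq-C(A)\tau$. Now use (i).
\end{proof}

\subsection{A priori estimates on higher derivatives}
\begin{lemma}\label{C2}
Let $\theta'$ be an invariant K\"ahler form near a compact set, with $\iota_Z\theta'=i\bar\partial f'$. Let $\omega=\theta'+\ddb\varphi>0$ and $f=f'+Z\varphi$, and suppose that
\[
\log(\omega^n/\theta'^n)=\Gamma:=\Gamma_1(f)\varphi+\Gamma_2(f)+F
\]
for smooth functions $\Gamma_1,\Gamma_2$ of one variable and a smooth function $F$. Put $S:=\tr_\omega\theta'$ and $L:=\Delta-\Gamma_fZ$, where $\Gamma_f:=\Gamma_1'(f)\varphi+\Gamma_2'(f)$. Then on the compact set,
\[
L(\log S-A\varphi+\varphi^2)\geq S-A',
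\]
where $A,A'$ depend only on the data and on bounds for $|\varphi|$ and $|f|$.
\end{lemma}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ denote the inner product of $\omega$. The Chern-Lu inequality states that $\Delta\log S\geq\langle\Ric(\omega),\theta'\rangle/S-CS$, and here $\Ric(\omega)=\Ric(\theta')-\ddb\Gamma$. We also have $ZS=-\langle\ddb f,\theta'\rangle+O(S)$. So the terms containing $\ddb f$ cancel in $L\log S$. The remaining terms of $\ddb\Gamma$ are controlled by
\[
\langle i\partial f\wedge\bar\partial f,\theta'\rangle=|Z|^2_{\theta'},\qquad |\langle i\partial f\wedge\bar\partial\varphi,\theta'\rangle|\leq CS^{1/2}|\partial\varphi|_\omega,\qquad\ddb\varphi=\omega-\theta' .
\]
Since $\Gamma$ is bounded, $S$ is bounded below. Hence $L\log S\geq-C(1+S+|\partial\varphi|_\omega)$. To conclude, use $L\varphi=-S+O(1)$ and $L\varphi^2=2\varphi L\varphi+2|\partial\varphi|^2_\omega$.
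\end{proof}

A bound on $S$ makes $\omega$ uniformly equivalent to $\theta'$. Then $f$ is Lipschitz, and so is $\Gamma$. The interior $C^{2,\alpha}$-estimate of \cite{TWWY} and Schauder theory then bound all derivatives of $\varphi$.

\section{Solutions of finite height}\label{finite}

\begin{prop}\label{approx}
Let $K\geq1$, and let $\ell$ be sufficiently large. Let $w$ be a smooth basic function with $|w|\leq K\ell$ such that $\omega^w:=\vartheta+\ell\omega_B+\ddb w$ is transversely K\"ahler and
\[
K^{-1}V(\ell)\lambda\leq(\omega^w)^m\leq KV(\ell)\lambda .
\]
Then there is a solution of height $\ell-2$ with $|\Xi_s-w|\leq C(K)(\ell-s)$ for $\ell/2\leq s<\ell-2$.
\end{prop}

\begin{proof}
\emph{Step 1: barriers.} Fix $s_-<\min_Ef_\theta$. Choose a smooth unbounded nondecreasing function $\eta$ on $(-\infty,\ell)$ that vanishes on $(-\infty,\ell-1]$ and has integral one. For a large constant $K_1=K_1(K)$, set
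\begin{align*}
y_-(s)&:=\log W(s)+n\log(s/\ell)-K_1+\eta(s),&&0<s<\ell,\\
y_+(s)&:=\log\Big(V(\ell)\int_{s_-}^se^{\kappa t}dt\Big)+K_1+\eta(s),&&s_-<s<\ell .
\end{align*}
Both are increasing bijections onto $\R$. The convex functions $k_\pm(x):=\sup_s(sx+\int_s^\ell y_\pm)$ satisfy $k_\pm'(y_\pm(s))=s$. On $M^\circ$ define
\[
u_-:=k_-(\rho_0+w/\ell),\qquad u_+:=w+k_+(\rho_0),\qquad f_\pm:=Zu_\pm .
\]

At a point where $f_-=s$, the transverse part of $\omega_{u_-}$ is $(1-s/\ell)\vartheta+(s/\ell)\omega^w$. Hence $\omega_{u_-}$ is K\"ahler and
\[
\omega_{u_-}^n\geq\frac{(s/\ell)^mV(\ell)}{C(K)\,e^{y_-}\dot y_-}\,\Theta .
\]
For $s\leq\ell-1$ we have $e^{y_-}\dot y_-\leq Ce^{-K_1}(s/\ell)^me^{\kappa s}V(\ell)$. So $u_-$ is a strict subsolution where $f_-\leq\ell-1$.

Next, $\omega_{u_+}\leq\omega^w+k_+''\,i\partial\rho_0\wedge\bar\partial\rho_0$, and $e^{y_+}\dot y_+=e^{K_1}e^{\kappa s}V(\ell)$ for $s\leq\ell-1$. So $u_+$ is a strict supersolution where $f_+\leq\ell-1$.

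The Legendre transforms of $u_\pm$ are
\[
\psi^-_s=\frac s\ell\,w+\int_s^\ell y_-,\qquad\psi^+_s=w+\int_s^\ell y_+ .
\]
For $K_1$ large we have $y_+\geq y_-+K$. Hence $\psi^-\leq\psi^+$, and so $u_-\leq u_+$. Moreover,
\begin{equation}\label{squeeze}
\Big|\psi_s^\pm-w-\int_s^\ell\log W\Big|\leq C(K)(\ell-s)\qquad\text{for }\ell/2\leq s\leq\ell-1 .
\end{equation}

On approaching $E$, the function $u_-$ stays bounded, while $u_\theta\to+\infty$ and $u_+-u_\theta\to+\infty$. Take $x$ as in Lemma \ref{core}. On $\{\rho_0\leq-x\}$, replace $u_-$ by its regularised maximum with $\gamma_x^*u_\theta-A$, where $A$ is large. Since $\log\det$ is concave, this preserves strict subsolutions. We obtain a K\"ahler potential $\underline u$ on $M$ with $u_-\leq\underline u\leq u_++1$, equal to $u_-$ on $\{\rho_0\geq-x\}$. It is a strict subsolution where $\underline f:=Z\underline u\leq\ell-1$.

Choose $R$ so large that on $\{\rho_0\geq R-5\}$,
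\begin{equation}\label{far}
0\leq u_\pm-w-\ell\rho_0\leq1,\qquad f_\pm>\ell-\tfrac12 .
\end{equation}
Let $\chi(\rho_0)$ be a cut-off function equal to $1$ for $\rho_0\leq R-5$ and to $0$ for $\rho_0\geq R$, with $|\chi'|\leq\frac14$. Put $q:=\chi\cdot(u_++1-\underline u)\geq0$. Then $q\to+\infty$ at $E$, and $Z(\underline u+q)>\ell-1$ on $\{\rho_0\geq R-5\}$.

\emph{Step 2: compactification.} Choose a subgroup $\C^*\subset T^\C$ with positive weights on $\C^N$. Then
\[
\bar M:=\big((M\times\C)\setminus(E\times\{0\})\big)/\C^*=M\cup(M^\circ/\C^*)
\]
is a compact complex orbifold on which $T^\C$ acts. Let $\tilde\rho,\tilde\vartheta,\tilde u_\theta$ be the analogues of $\rho_0,\vartheta,u_\theta$ for the generator of this subgroup. For $A$ large, $\tilde\vartheta+\ddb(A\tilde\rho+e^{-\tilde\rho})$ extends as a K\"ahler form across the divisor at infinity. Near a distant level set $\{\tilde\rho=R_1\}$, take the regularised maximum of $\tilde u_\theta+\underline u-u_\theta$ and $A(\tilde\rho-R_1)+e^{-\tilde\rho}$.

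In this way we modify $\underline u$ outside $\{\rho_0\leq R\}$ so that $\underline\omega:=\omega_{\underline u}$ extends to a K\"ahler form on $\bar M$. The function $\underline f$ extends smoothly. As it increases along flow lines, $\underline f\geq\ell-1$ outside $\{\rho_0\leq R\}$. Fix a smooth volume form $\Theta'$ on $\bar M$ equal to $\Theta$ on $\{\rho_0\leq R\}$, and put $F:=\log(e^{\kappa\underline f}\underline\omega^n/\Theta')$.

\emph{Step 3: a penalised equation.} Let $\zeta\geq0$ be a smooth function equal to $0$ on $(-\infty,\ell-2]$ and to a large constant $\zeta_0$ on $[\ell-1,\infty)$. For $\delta\in(0,1]$ and $t\in[0,1]$, consider on $\bar M$ the equation
\[
\log\frac{e^{\kappa f}\omega^n}{e^{\kappa\underline f}\underline\omega^n}=(\zeta(f)+\delta)(\varphi-t)-tF,\qquad\omega=\underline\omega+\ddb\varphi,\quad f=\underline f+Z\varphi .
\]
For $t=0$ it is solved by $\varphi=0$. The linearisation is invertible, since its zeroth order coefficient is negative. The maximum principle bounds $|\varphi|$ in terms of $\delta$. The function $f$ is bounded because its extrema lie at zeros of $Z$. Lemma \ref{C2} then gives all higher estimates. By the continuity method there is a solution for $t=1$, that is, of
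\begin{equation}\label{pen}
e^{\kappa f}\omega^n=e^{(\zeta(f)+\delta)(\varphi-1)}\Theta' .
\end{equation}

We claim that $0\leq\varphi\leq q+2$ if $\zeta_0$ is large, independently of $\delta$. At a negative minimum of $\varphi$ we would have $F\leq-\zeta(\underline f)$. But $F>0$ where $\underline f\leq\ell-1$, and $F>-\zeta_0$ everywhere, so this is impossible. At a maximum of $\varphi-q$ exceeding $2$, we would have $f=Z(\underline u+q)$, $\omega\leq\underline\omega+\ddb q$ and $e^{\kappa f}\omega^n\geq e^{\zeta(f)}\Theta'$. If $f<\ell-1$ there, then the point lies in $\{\rho_0<R-5\}$, and this contradicts the supersolution property of $u_+$. Otherwise the point lies in a fixed compact subset of $\bar M\setminus E$, and we get a contradiction for $\zeta_0$ large. This proves the claim.

Near $E$, where $q$ is unbounded, $\varphi$ is bounded above by comparison with the supersolution of Lemma \ref{core}. Indeed, at an interior maximum either $\varphi\leq1$, or else $e^{\kappa f}\omega^n\geq\Theta$. So $\varphi$ is bounded independently of $\delta$, and by Lemma \ref{C2} we may let $\delta\to0$ in \eqref{pen}.

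The limit $u:=\underline u+\varphi$ satisfies $u_-\leq u\leq u_++3$ on $\{\rho_0\leq R\}$. By \eqref{far} and convexity along flow lines, $f\geq\ell-1$ on $\{\rho_0=R\}$. Hence $u$ is a solution of height $\ell-2$ on $\{f<\ell-2\}$, and $\psi^-_s\leq\psi_s\leq\psi_s^++3$. After adding a constant to $u$, the required bound follows from \eqref{squeeze}.
\end{proof}

\section{Monotonicity and blow-downs}\label{blow}

Let $u$ be a solution. For $1\leq\tau<\ell$, put $\epsilon:=1/\tau$ and $\varphi:=\Xi_\tau/\tau$, so that $\omega_\tau=\tau(\omega_\epsilon+\ddb\varphi)$. With $\nu:=e^{-\varphi}\lambda/\int e^{-\varphi}\lambda$ and $p:=p_\tau$, define
\begin{gather*}
H:=\int\log(p/\nu)\,p,\qquad\cI:=\int\log(p/\nu)\,(p-\nu),\\
\cF(\tau):=-\log\int e^{-\varphi}\lambda-\cE_\epsilon(\varphi)-\beta H .
\end{gather*}
Thus $H$ is a relative entropy and $\cI$ is its symmetrisation, so $0\leq H\leq\cI$. These quantities do not change when a constant is added to $u$.

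\begin{lemma}\label{mono}
With $'$ denoting $\tau\partial_\tau$, we have
\[
\cF'=(1+\beta)\,\cI-\beta'H+(\epsilon\partial_\epsilon\cE_\epsilon)(\varphi).
\]
\end{lemma}

\begin{proof}
The function $\varphi'=\dot\Xi-\varphi$ differs from $\log(\nu/p)$ by a constant. Hence $\cI=\int\varphi'(\nu-p)$. Since $(\log\nu)'=-\varphi'+\int\varphi'\nu$, we find that $H'=-\int\varphi'p'-\cI$. By \eqref{level}, the derivative of the first two terms of $\cF$ is
\[
\int\varphi'(\nu-\mu)+\epsilon\partial_\epsilon\cE_\epsilon=\cI-\beta\int\varphi'p'+\epsilon\partial_\epsilon\cE_\epsilon=\cI+\beta(H'+\cI)+\epsilon\partial_\epsilon\cE_\epsilon .\qedhere
\]
\end{proof}

Now let $u_j$ be solutions of heights $\ell_j$, let $\tau_j\to\infty$, and let $0<s_*\leq\liminf\ell_j/\tau_j$. We say that the sequence is \emph{controlled on $(0,s_*)$ at the scales $\tau_j$} if, after adding constants to the $u_j$, for every $s_1<s_*$ and all large $j$,
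\[
|\Xi^j_\tau|\leq C(s_1)\tau_j\qquad\text{for }1\leq\tau\leq s_1\tau_j .
\]

\begin{prop}\label{blowdown}
For a controlled sequence, after passing to a subsequence, the functions $\Psi^j_s:=\Xi^j_{s\tau_j}/\tau_j$ converge in $L^1$ to $s\phi_s$ for every $s\in(0,s_*)$, where $\phi_s\in\cH$. The functions $\cF_j(s\tau_j)$ converge locally uniformly to a function $\cF_\infty(s)$. Moreover:
\begin{enumerate}
\item $\cF_\infty$ is nondecreasing and $\cF_\infty(s)\leq\cD(\phi_s)$.
\item If $\cF_\infty$ is constant on an interval, then on that interval $\phi_s$ is a fixed Calabi-Yau potential up to additive constants, and $\cF_\infty=\cD(\phi_s)$.
\item $\cF_\infty\geq\inf_\cH\cD$.
\item If $\cD$ is bounded below and $\sigma_j\cdot u_j$ is also controlled at the scales $\tau_j$, then the $\sigma_j$ are bounded. Along a subsequence, the two sequences have the same $\cF_\infty$.
\end{enumerate}
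\end{prop}

\begin{proof}
Let $I\subset(0,s_*)$ be a compact interval. By \eqref{semi}, $\partial_s^2\Psi^j$ is bounded above on a neighbourhood of $I$. So $|\partial_s\Psi^j|$ and $\int_I|\partial_s^2\Psi^j|\,ds$ are bounded, uniformly on $\Sigma$ and in $j$. By compactness, along a subsequence, $\sup_I|\Psi^j_s-\Psi_s|\to0$ almost everywhere and in $L^1$. Here $\Psi_s=s\phi_s$ with $\phi_s\in\cH$, and $\Psi_s$ is Lipschitz in $s$ for the supremum norm. By semi-concavity, $\partial_s\Psi^j\to\partial_s\Psi$ almost everywhere and boundedly.

Consequently, for almost every $s$, the quantities $p,\nu,H,\cI$ converge to the analogous quantities $p_s,\nu_s,H_s,\cI_s$ formed from $p_s:=e^{-\partial_s\Psi}\lambda$ and $\nu_s:=\nu_{\phi_s}$.

By \eqref{level}, $\int_I\mu^j_{s\tau_j}\,ds\leq C\lambda$ pointwise. Therefore
\[
\int_I\int|\Psi^j_s-\Psi_s|\,\mu^j_{s\tau_j}\,ds\to0 ,
\]
and along a further subsequence Lemma \ref{conv} applies for almost every $s$. By Lemma \ref{mono}, \eqref{Ebound} and \eqref{W}, the functions $\cF_j(s\tau_j)$ are uniformly Lipschitz on $I$. Their limit satisfies, for almost every $s$,
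\begin{equation}\label{limitmono}
\cF_\infty=\cD(\phi_s)-\beta_\infty H_s,\qquad s\,\partial_s\cF_\infty=(1+\beta_\infty)\,\cI_s .
\end{equation}
This proves (i). Passing to the limit in \eqref{level} also gives, in the sense of distributions in $s$,
\begin{equation}\label{limiteq}
\pi_*\MA(\phi_s)=\pi_*(p_s+\beta_\infty s\,\partial_sp_s).
\end{equation}

(ii) Here $\cI_s=0$, so $p_s=\nu_s$. Thus $s\partial_s\phi_s=\partial_s\Psi-\phi_s$ is constant on $\Sigma$. Then $p_s=\nu_s$ is independent of $s$, and \eqref{limiteq} is the Calabi-Yau equation.

(iii) Let $g(s):=\inf\cD-\cF_\infty(s)$, and suppose that $g(s_1)>0$. Since $g\leq\beta_\infty H_s$, we must have $\beta_\infty=1/d$. Then \eqref{limitmono} gives $s\,\partial_sg\leq-(d+1)g$. Hence $g(s)\geq g(s_1)(s_1/s)^{d+1}$ for $s<s_1$. On the other hand, $|\Psi_s|\leq C$ and $\partial_s^2\Psi\leq C/s$ for small $s$. So $|\phi_s|+|\partial_s\Psi|\leq C/s$, and $g\leq H_s\leq C/s$. This is a contradiction as $s\to0$.

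(iv) The $\sigma_j$ are bounded by \eqref{proper}. If $\sigma_j\to\sigma$, then the second limit is $\sigma\cdot\phi_s$, and $p_s,\nu_s$ are replaced by their pull-backs. Now use Lemma \ref{gauge}(iii) and \eqref{limitmono}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofA}

Fix $\kappa\in\{0,1\}$ and take $\theta$ in the given class. Write $\rho_*=\rho_0+\phi_*$, normalised by $\int e^{-\phi_*}\lambda=1$, and set $\cD_*:=\cD(\phi_*)=\min\cD$. By polystability and Lemma \ref{gauge}(iii), every Calabi-Yau potential has $\cD=\cD_*$.

\subsection{The approximating sequence}
Choose smooth basic functions $g_j$, uniformly bounded above and away from zero, with $\int g_j\lambda=1$ and $g_j\to e^{-\phi_*}$ in $L^1$. Let $\ell_j:=2^j$. Let $w_j$ be given by Proposition \ref{yau} at level $\ell_j$ with density $g_j$, and let $u_j$ be the corresponding solution from Proposition \ref{approx}.

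\begin{lemma}\label{top}
The sequence $u_j$ is controlled on $(0,1)$ at the scales $\ell_j$. Every blow-down at these scales has $\cF_\infty\equiv\cD_*$, and $\phi_s-\phi_*$ is constant on $\Sigma$ for each $s$.
\end{lemma}

\begin{proof}
Control follows from Propositions \ref{approx} and \ref{C0}(i). Let $\phi$ be an $L^1$-limit of $w_j/\ell_j$. Since the $g_j$ are bounded, Lemma \ref{conv} gives $\pi_*\MA(\phi)=\pi_*(e^{-\phi_*}\lambda)$. By Jensen's inequality and \eqref{concave},
\[
\cD(\phi)\leq\int(\phi-\phi_*)e^{-\phi_*}\lambda-\cE(\phi)\leq-\cE(\phi_*)=\cD_* .
\]
So equality holds in Jensen's inequality, and $\phi-\phi_*$ is constant. By Proposition \ref{approx}, $|s\phi_s-\phi|\leq C(1-s)$ for $s\geq\frac12$. Hence $\cD(\phi_s)\to\cD_*$ as $s\to1$. Proposition \ref{blowdown}(i) and (iii) give $\cF_\infty\equiv\cD_*$, and (ii) completes the proof.
\end{proof}

\subsection{The estimate across scales}
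Put $A_*:=\int e^{-4(\phi_*-\sup\phi_*)}\lambda$. We call a level $\tau$ \emph{good} for a solution if in some gauge
\[
\int\exp\big(-4(\Xi_\tau-\sup\Xi_\tau)/\tau\big)\,\lambda\leq A_*+1 .
\]
In such a gauge, Proposition \ref{C0}(ii) gives, after adding a constant,
\begin{equation}\label{good}
|\Xi_s|\leq C\tau\qquad\text{for }1\leq s\leq\tau/2 .
\end{equation}
From now on $C$ may also depend on $\phi_*$. A level is \emph{dyadic} if it is a power of $2$.

\begin{prop}\label{allgood}
There is a constant $\tau_0$ such that for all large $j$, every dyadic level in $[\tau_0,\ell_j/2]$ is good for $u_j$.
\end{prop}

\begin{proof}
Suppose not. Then along a subsequence, the largest dyadic level $\tau_j\leq\ell_j/2$ that is not good tends to infinity. By Lemma \ref{top} and dominated convergence, for each fixed $k\geq1$ the level $2^{-k}\ell_j$ is good when $j$ is large. Hence $\ell_j/\tau_j\to\infty$.

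For each dyadic $\tau\in[\tau_j,\ell_j/16]$, choose a gauge that is good at the level $8\tau$, and let $\hat\cF_j(\tau)$ be the value of $\cF(\tau)$ in that gauge. By \eqref{good}, every sequence of such levels is controlled on $(0,4)$ in these gauges. In particular, the numbers $\hat\cF_j(\tau)$ are bounded. Let $\tau_j'$ maximise $\hat\cF_j$. Pass to a subsequence along which $\hat\cF_j(\tau_j')\to\cF^+$, and blow down at the scales $\tau_j'$. Then $\cF_\infty(1)=\cF^+$.

We claim that $\cF^+=\cD_*$. If $\ell_j/\tau'_j$ is bounded along a subsequence, this follows from Lemma \ref{top} and Proposition \ref{blowdown}(iv). Otherwise $2\tau'_j\leq\ell_j/16$ for large $j$, so $\hat\cF_j(2\tau_j')\leq\hat\cF_j(\tau_j')$. By Proposition \ref{blowdown}(iv), $\cF_\infty(2)\leq\cF_\infty(1)$. Thus $\cF_\infty$ is constant on $[1,2]$. By Proposition \ref{blowdown}(ii), $\phi_1$ is a Calabi-Yau potential and $\cF^+=\cD(\phi_1)=\cD_*$. This proves the claim.

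Now blow down at the scales $\tau_j$. This time $\cF_\infty(1)\leq\cF^+=\cD_*$, so $\cF_\infty\equiv\cD_*$ on $(0,1]$ by Proposition \ref{blowdown}(i) and (iii). Hence $\phi_1$ is a Calabi-Yau potential. By polystability, after a further fixed change of gauge, $\Xi^j_{\tau_j}/\tau_j$ converges boundedly and in $L^1$ to $\phi_*$ plus a constant. So $\tau_j$ is good for large $j$, which is a contradiction.
\end{proof}

\subsection{Existence}
We may assume that $\tau_0\geq\max\{\tau_G,2\}$ is dyadic. Put $u_j$ in a gauge that is good at the level $2\tau_0$, and normalise it by $\sup\Xi^j_{\tau_0}=0$. By \eqref{good}, and by \eqref{proper} at the level $\tau_0$, the good gauges at any fixed higher level stay bounded as $j\to\infty$. Hence $\Xi^j_s$ is bounded independently of $j$ for $s$ in any compact subset of $[1,\infty)$.

By \eqref{semi}, the same holds for $x^j_s$ when $s\geq2$. By Proposition \ref{grad}, $\dot x^j_s\geq1/(Cs)$ for $2\leq s\leq\ell_j/4$. So for each $s\geq2$ the sets $\{f_j\leq s\}$ lie in a fixed compact set, and any given compact set lies in $\{f_j\leq s\}$ for $s$ and then $j$ large.

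Fix $s\geq2$ and put $\varphi_j:=u_j-u_\theta$. On $\{f_j=s\}$ we have $u_j=\psi^j_s+sx^j_s$, so $\varphi_j$ is bounded there. The supersolution of Lemma \ref{core} then bounds $\varphi_j$ above on $\{f_j\leq s\}$. The inequality $u_j\geq\psi_s^j+s\rho_0$ bounds $\varphi_j$ below outside any fixed neighbourhood of $E$. The subsolution of Lemma \ref{core} extends this bound across $E$.

Now apply Lemma \ref{C2} with $\theta'=\theta$ and $L=\Delta+\kappa Z$. With $\delta:=s-f_j$, Proposition \ref{grad} gives $L\log\delta=-\delta^{-1}-Q\delta^{-2}\geq-C(s)\delta^{-2}$. The maximum principle, applied to $\log S-A\varphi_j+\varphi_j^2+2\log\delta$, gives $\delta^2S\leq C(s)$.

Thus a subsequence of the $\varphi_j$ converges smoothly on compact sets. The limit is a solution $u$ of infinite height on all of $M$, with $\omega=\theta+\ddb\varphi$. Every dyadic level $\tau\geq\tau_0$ is good for $u$, because the good gauges of the $u_j$ at that level converge along a subsequence.

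\subsection{Completeness and asymptotics}
By Proposition \ref{grad}, $Q\leq1$ if $\kappa=1$ and $Q\leq C(1+|f|)$ if $\kappa=0$. So $f$, respectively $(1+|f|)^{1/2}$, is a proper Lipschitz function, and $\omega$ is complete. For $\kappa=1$ we have $\tr_\omega\Ric(\omega)=1-Q$. This equals $1$ at a zero of $Z$, so $\omega$ is not Ricci-flat.

In a good gauge, \eqref{good} and \eqref{semi} bound $\dot\Xi=\log W-x$ on $[\tau/2,\tau]$. So the flow takes time at most $\kappa\tau+C$ to pass from $\{f=\tau/2\}$ to $\{f=\tau\}$, and this statement does not depend on the gauge. By the Cauchy-Schwarz inequality, the corresponding flow segments have length at most $C\sqrt{\tau(\kappa\tau+1)}$. Summing over dyadic levels, the distance from a fixed point is comparable at infinity to $f$ if $\kappa=1$, and to $\sqrt f$ if $\kappa=0$. The volume of $\{0\leq f\leq\tau\}$ is a constant multiple of $\int_0^\tau V$, which is comparable to $\tau^d$. This gives the stated volume growth.

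Finally, define $\hat\cF(\tau)$ for $u$ as in the proof of Proposition \ref{allgood}. A blow-down along dyadic levels realising $\limsup_{\tau\to\infty}\hat\cF$ has $\cF_\infty(2)\leq\cF_\infty(1)$. So this upper limit equals $\cD_*$. As before, every blow-down of $u$ along dyadic levels then has $\cF_\infty\equiv\cD_*$ on $(0,1]$. After a bounded change of gauge, $\partial_s\Psi=\phi_*$ on this interval. By semi-concavity, $\partial_s\Psi^j\to\phi_*$ boundedly and in $L^1$, uniformly for $s\in[\frac14,\frac12]$. On the level set $\{f=\tau\}$ we have
\[
\rho_*-\log W(\tau)=x_\tau+\phi_*-\log W(\tau)=\phi_*-\dot\Xi_\tau .
\]
Since $\log W-\Lambda$ has a limit, this proves the last assertion of Theorem \ref{main}.\qed

\section{Proofs of Theorem \ref{converse} and Corollary \ref{examples}}\label{proofB}

\subsection{Rigid fibrations}
We use Berndtsson's convexity theorem \cite{Ber}, in the form given in \cite[Appendix C]{BBEGZ}.

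\begin{theorem}\label{bern}
Let $Y$ be a compact K\"ahler manifold and let $L$ be a line bundle on $Y$ with $h^0(K_Y+L)=1$ and $h^1(K_Y+L)=0$. Suppose that $L=P+\Delta$, where $P$ is a semipositive $\mathbb Q$-line bundle and $\Delta$ is a simple normal crossing $\mathbb Q$-divisor with coefficients in $(0,1)$. Let $\phi_t$, $0<\operatorname{Re}t<1$, be a bounded family of metrics on $P$ that is jointly plurisubharmonic, independent of $\operatorname{Im}t$, and Lipschitz in $t$. Let $e$ generate $H^0(K_Y+L)$. Then $-\log\int_Y|e|^2e^{-\phi_t-\phi_\Delta}$ is convex in $t$. If it is affine, then there is a holomorphic vector field $\xi$ on $\{e\neq0\}$ with $(\mathcal L_\xi+\partial_t)\,\ddb\phi_t=0$.
\end{theorem}

\begin{prop}\label{rigid}
A rigid fibration with $M$ K\"ahler that admits a Calabi-Yau potential is polystable.
\end{prop}

\begin{proof}
The quotient $Y_0:=M^\circ/\C^*$ is a compact K\"ahler orbifold. It has $b_1=0$, and hence $H^1(\mathcal O_{Y_0})=0$. Cone potentials are the bounded plurisubharmonic metrics on an ample $\mathbb Q$-line bundle over the projective variety $(C_0\setminus\{0\})/\C^*$. The pull-back of this bundle to $Y_0$ is $-K_{Y_0}$, and $e^{-\phi}\lambda$ is the volume form defined by the metric $\phi$.

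Let $q:Y\to Y_0$ be a log resolution, with $K_Y=q^*K_{Y_0}+\sum c_kE_k$ and $c_k>-1$. Set $L:=-K_Y+\sum\lceil c_k\rceil E_k$ and $P:=-q^*K_{Y_0}$. Then $h^0(K_Y+L)=1$. Relative Kawamata-Viehweg vanishing gives $h^1(K_Y+L)=h^1(\mathcal O_{Y_0})=0$.

Let $\phi_0$ be a Calabi-Yau potential and let $\phi_1\in\cH$. Join them by the bounded weak geodesic $\phi_t$ on $(C_0\setminus\{0\})/\C^*$. It is Lipschitz in $t$, and $\cE$ is affine along it \cite{Ber,BBEGZ}. By Theorem \ref{bern}, $\cD(\phi_t)$ is convex. By \eqref{concave} and the Calabi-Yau equation, its right derivative at $t=0$ is nonnegative. Hence $\phi_0$ minimises $\cD$.

If $\phi_1$ is also a Calabi-Yau potential, then $\cD(\phi_t)$ is constant. We obtain a holomorphic vector field $\xi$ on $Y_0$ outside a set of codimension two. Over the locus where the action is free, $\iota_Z\Omega$ exhibits $M^\circ$ as a covering of $K_{Y_0}$ minus its zero section. So $\xi$ lifts to a holomorphic vector field commuting with $Z$, which extends to $M^\circ$ by Hartogs' theorem. Rigidity forces $\xi=0$. Hence $\phi_1-\phi_0$ is constant.
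\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Since $b_1(M)\leq b_1(M^\circ)=0$, every K\"ahler class is Hamiltonian. Since $G$ is trivial, the metrics given by Theorem \ref{main} are radial. So (i) implies (iii) by Proposition \ref{rigid}. Clearly (iii) implies (ii).

Assume (ii), and take $\theta$ to be the given metric. The invariant function $h:=\log(e^{\kappa f}\theta^n/\Theta)$ is pluriharmonic. Then $Zh$ is holomorphic and real, and it vanishes at a zero of $Z$, so $Zh\equiv0$. As $h$ is constant on the compact connected analytic set $E$, it is constant on $M$. After pulling back by some $\gamma_x$, we therefore have a solution of infinite height.

This solution is radial, so $\dot\Xi_\tau$ is bounded and $\Xi_\tau=O(\tau)$. Hence every sequence of scales is controlled on $(0,\infty)$, and $\cF$ is bounded. Blow down along scales realising $\limsup_{\tau\to\infty}\cF$. Then $\cF_\infty(2)\leq\cF_\infty(1)$, and Proposition \ref{blowdown}(i) and (ii) produce a Calabi-Yau potential.
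\end{proof}

\subsection{Examples}
\begin{proof}[Proof of Corollary \ref{examples}]
(i) Let $M$ be the moduli space for a curve $S$, and let $\pi$ be the Hitchin map onto $C_0=\bigoplus_{j=2}^kH^0(S,K_S^j)$. This is a proper Lagrangian fibration with connected fibres \cite{Hit}. The group $\C^*$ acts by scaling the Higgs field, and the holomorphic symplectic form $\Omega_I$ has weight one. Taking $\Omega=\Omega_I^d$ gives a conical Calabi-Yau fibration with $T=S^1$.

We check rigidity. The cotangent bundle of the simply connected moduli space of stable bundles is Zariski open in $M$, and $E$ has codimension $d\geq2$. So $b_1(M^\circ)=0$, and holomorphic vector fields on $M^\circ$ extend to $M$. The fixed locus of a nontrivial element of $\C^*$ is isotropic, so it has codimension at least $d$.

A holomorphic vector field commuting with $Z$ descends to a complete vector field on $C_0$. It is therefore complete, as $\pi$ is proper. By Baraglia's theorem \cite{Bar}, $\operatorname{Aut}(M)=(\C^*\times\Gamma)\ltimes\mathrm{Vert}_0$, where $\Gamma$ is finite. Here $\mathrm{Vert}_0$ is the group of holomorphic one-forms on $C_0$, acting through the flows of their $\Omega_I$-duals. An element of $\mathrm{Vert}_0$ commutes with $\C^*$ only if the one-form has weight one. All weights of $C_0$ are at least two, so the centraliser of $\C^*$ is $\C^*\times\Gamma$. The fibration is thus rigid.

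It remains to solve \eqref{cone}. For $b\in C_0$, let $\alpha_1,\dots,\alpha_k$ be the multivalued one-forms on $S$ given by the roots of the characteristic polynomial $b$. Put
\[
\mathcal K(b):=\int_S\sum_j i\,\alpha_j\wedge\bar\alpha_j .
\]
This function is continuous, positive away from $0$ and homogeneous of degree two, and $\log\mathcal K$ is plurisubharmonic. So $\rho:=d\log\mathcal K$ is a cone potential.

Away from the discriminant, $\mathcal K$ is the potential of the special K\"ahler metric; see \cite{BH}. That is, $\Omega_I$ identifies $T_bC_0$ with the holomorphic one-forms on the Prym variety $\pi^{-1}(b)$, and $\ddb\mathcal K$ is a constant multiple of their $L^2$ inner product on the spectral curve. By the Riemann bilinear relations, the Gram determinant of a basis of these forms is a constant multiple of the squared $L^2$-norm of their wedge product on the Prym variety. This says precisely that $(\ddb\mathcal K)^d=c\,\pi_*\Theta$ away from the discriminant. Neither side charges the discriminant, so \eqref{cone} holds. Now apply Proposition \ref{rigid} and Theorem \ref{main}.

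(ii) The pencil defines $\pi:M=K_Y\to\C^2$, and scaling the fibres of $K_Y$ makes this a rigid conical Calabi-Yau fibration. Here $\rho_0=\log|z|^2$ and $\omega_B$ is the Fubini-Study form on $\mathbb P^1$. Since the members of the pencil are at worst nodal, the density of $\pi_*\lambda$ on $\mathbb P^1$ has at most logarithmic poles, so it lies in $L^3$.

Extend $\cD$ to $W^{1,2}(\mathbb P^1)$. If $\phi$ has mean zero, then $-\cE(\phi)=J(\phi):=\frac1{4\pi}\int i\partial\phi\wedge\bar\partial\phi$. Onofri's inequality \cite{Ono} states that $\log\int e^{-2\phi}\omega_B\leq2J(\phi)+C$. Applying it to $\frac34\phi$ and using H\"older's inequality gives $\cD(\phi)\geq\frac14J(\phi)-C$. So $\cD$ has a minimiser in $W^{1,2}$. It solves the Euler-Lagrange equation and is continuous by elliptic regularity, so it is a Calabi-Yau potential. We conclude as in (i).

(iii) If $d=1$, then $\cH$ consists of the constants, and polystability is automatic.
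\end{proof}

\end{document}
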